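# Approximation schemes for vertex-weighted cut and connectivity problems in minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic polynomial-time approximation schemes (PTASes) for Odd Cycle Transversal, Vertex Multiway Cut, Node-Weighted Steiner Tree, Balanced Vertex Separator and Minimum Bisection on graphs excluding a fixed minor. Weights are arbitrary, and balance constraints are met exactly. To our knowledge, no PTAS had been given for any of these problems, even on planar graphs. All five rest on one structure theorem: the vertices of a minor-free graph can be split, at a $(1+\varepsilon)$ loss, so that the treewidth becomes $O(\varepsilon^{-1}\log n)$. The proof does not use the Robertson–Seymour structure theorem.

## 1. Introduction

Contraction decompositions have two classical uses: parameterized algorithms and approximation schemes. Bandyapadhyay et al. [1] proved a robust vertex version for minor-free graphs. It gives $n^{O(\sqrt k)}$-time algorithms for Odd Cycle Transversal, Vertex Multiway Cut and other permutation CSP deletion problems, where $k$ is the solution size. It does not give approximation schemes, because the width grows with the number of solution vertices in the contracted set. We supply these schemes.

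In **Permutation CSP Deletion**, each vertex $v$ has a cost $c(v)$ and a nonempty list $L(v)$ of labels. Each edge $uv$ carries a partial matching between $L(u)$ and $L(v)$. We must delete a cheapest vertex set so that the remaining vertices have a labelling in which the ends of every remaining edge are matched. (We omit the component-size constraints of [1].) Odd Cycle Transversal is a special case with two labels. Group Feedback Vertex Set is a special case in which the labels are the group elements.

In **Balanced Vertex Separator**, we are given $m$ and seek a partition $V=A\cup S\cup B$ with no $A$–$B$ edge and $|A|,|B|\le m$, minimizing $c(S)$.

**Theorem 1.** Fix $h$. On $n$-vertex $K_h$-minor-free graphs with nonnegative rational weights, the following problems have deterministic $(1+\varepsilon)$-approximation algorithms. The running times omit a factor polynomial in the input size.

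1. Permutation CSP Deletion with lists of size at most $\ell$, where $\ell\ge2$, in time $n^{O(\log \ell/\varepsilon)}$. This gives a PTAS for Odd Cycle Transversal, and for Group Feedback Vertex Set over any fixed finite group.
2. Balanced Vertex Separator and Minimum Bisection, in time $n^{O(1/\varepsilon)}$.
3. Node-Weighted Steiner Tree, in time $n^{O(1/\varepsilon)}$.
4. Vertex Multiway Cut with any number of terminals, in time $n^{O(1/\varepsilon^2)}$.

Parts 1 and 4 also hold for edge deletion.

The best previous polynomial-time guarantees known to us are as follows.

| Problem | Previous guarantee |
|---|---|
| Odd Cycle Transversal | $2.4$ on planar graphs [2], following [3] |
| Node-Weighted Steiner Tree | $2.4$ on planar graphs [2]; $O(1)$ on minor-free graphs [4] |
| Vertex Multiway Cut | $2$ [5]; a PTAS for the planar *edge* version [6] |
| Minimum Bisection | $O(\log n)$ [7]; a planar scheme that relaxes the balance [8] |

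### The structure theorem

A **splitting** of $G$ is a graph $H$ with two kinds of vertices. A *copy* stands for one vertex of $G$. A *hub* $p$ has an *anchor* $q_p\in V(G)$. There are also two kinds of edges. An *ordinary edge* joins copies of two vertices adjacent in $G$. A *tether* joins a copy to a hub. We require:

* **(S1)** Every vertex of $G$ has a copy, and every edge of $G$ is represented by an ordinary edge.
* **(S2)** Any two copies of $v$ are joined by a path consisting of hubs and copies of $v$.

Whenever some copy of $v$ is tethered to $p$, the splitting specifies one $v$–$q_p$ path $\pi(v,p)$ in $G$. For $c,x:V(G)\to\mathbb Q_{\ge0}$, define

$$\langle c,x\rangle=\sum_v c(v)x(v),\qquad \operatorname{ex}_H(c,x)=\sum_{\text{tethers (copy of }v,\ p)}c(v)\,x(\pi(v,p)).$$

Here $x(\pi)$ is the sum of $x$ over all vertices of $\pi$, including its ends.

**Theorem 2.** Fix $h$. Let $G$ be $K_h$-minor-free with $n\ge2$ vertices, let $\langle c,x\rangle>0$, and let $\varepsilon\in(0,1)$. In polynomial time one can compute a splitting $H$ of size $n^{O(1)}$, with a tree decomposition of width $O(\varepsilon^{-1}\log n)$, such that

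$$\operatorname{ex}_H(c,x)\le\varepsilon\langle c,x\rangle .$$

For deletion problems, $c$ is the cost and $x$ indicates the solution. For Steiner tree the roles are exchanged.

### Relation to earlier work

Following [9, 10], Le [11] recently embedded *edge-weighted* minor-free metrics into treewidth $O(\varepsilon^{-1}\log n)$ with expected distortion $1+\varepsilon$, using the Robertson–Seymour theorem. He obtained PTASes for edge-weighted connectivity problems. Theorem 2 implies such an embedding, with Steiner points (Section 5). Our result for Minimum Bisection, which is an edge problem, can also be derived by combining [11] with the duality of [7, 12].

Vertex weights are the main new point. A vertex is paid for once, however many neighbours it has, so its weight cannot simply be moved to its edges. We have not been able to consult the recent preprint [13], and this comparison does not take it into account.

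We use several known ideas:

* The shape of the recursion follows [9, 10].
* Balls holding a $1/t^2$ fraction of the volume, normalization by the distance to a net, and a minimax step all appear in [11].
* Lemma 6 adapts the reweighting argument of [14].
* Lemma 7 is a deterministic variant of the connected 0-extensions of [15].

## 2. Tools

Assume $h\ge4$. The constants in $O(\cdot)$ depend only on $h$. All graphs in this section are $K_h$-minor-free, and all constructions take polynomial time. We write $N(Y)$ and $N[Y]$ for the open and closed neighbourhoods of a vertex set.

For positive vertex lengths $x$, let $d_x(u,v)$ be the minimum of $x(\pi)$ over $u$–$v$ paths $\pi$. Thus $d_x(v,v)=x(v)$, and the triangle inequality holds. Put $\operatorname{diam}_x(Y)=\max_{u,v\in Y}d_x(u,v)$, with distances measured in the whole graph. The ball $B_x(v,r)=\{u:d_x(v,u)\le r\}$ is connected or empty.

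We use two known facts.

**Fact A** [16]. There is $\delta=O(1)$ such that every $K_h$-minor-free simple graph has at most $\delta|V|$ edges.

**Fact B** [17, 18]. There are $k,K=O(1)$, with $K\ge 1$, such that the following holds. Given edge lengths and $r>0$, one can compute $k$ partitions of $V$ into sets of weak diameter at most $Kr/2$, such that every ball of radius $r$ lies inside one of these sets.

Filtser [19] achieves $k=O(h^2)$ and $K=O(h)$ in expected polynomial time. With his bounds, the constant in our width bound is polynomial in $h$.

**Lemma 3.** Given vertex lengths $x$ and $r>0$, the vertices with $x(v)\le r$ can be partitioned into *clusters* with $\operatorname{diam}_x\le Kr$. The clusters can be coloured with $k$ colours so that distinct clusters of one colour are at distance more than $r$.

*Proof.* Give each edge $uv$ length $(x(u)+x(v))/2$. The resulting metric $d'$ satisfies $d'\le d_x\le2d'$ on distinct vertices. Assign each vertex to a set from Fact B that contains its $r$-ball. Colour it by the partition to which that set belongs. ∎

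**Lemma 4 (neighbourhoods).** Let $\kappa=4\delta+1$. If $Y_1,\dots,Y_m$ are disjoint connected sets and $0\le b(v)\le\theta$ for all $v$, then

$$\sum_i b(N[Y_i])\le\kappa\,(b(V)+m\theta).$$

In particular, if $b(N[Y_i])\ge2\kappa\theta>0$ for every $i$, then $m\le b(V)/\theta$.

*Proof.* Let $X\subseteq V$. Select each $Y_i$ independently with probability $1/2$, and contract the selected sets. Keep the contracted vertices and the vertices of $X$ outside the selected sets.

Each pair $(u,i)$ with $u\in X\cap N(Y_i)$ gives its own edge of this minor with probability at least $1/4$. By Fact A there are at most $4\delta(|X|+m)$ such pairs. Hence $\sum_i|X\cap N[Y_i]|\le\kappa(|X|+m)$. Take $X=\{v:b(v)>s\}$ and integrate over $s\in(0,\theta)$. ∎

**Lemma 5 (locally cheap cuts).** There is $\beta=O(1)$ with the following property. Given lengths $\rho$, a number $\Delta>0$, and a family $\mathcal Y$ of nonempty vertex sets with weights $a_Y\ge0$, one can find $S\subseteq V$ such that:

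1. Every component of $G-S$ has $\operatorname{diam}_\rho\le\Delta$.
2. For every $\mathcal F\subseteq\mathcal Y$,
$$\sum_{Y\in\mathcal F,\ Y\cap S\ne\emptyset}a_Y\le\frac\beta\Delta\sum_{Y\in\mathcal F^+}a_Y\operatorname{diam}_\rho(Y).$$
Here $\mathcal F^+$ consists of $\mathcal F$ and all members of $\mathcal Y$ within distance $\Delta$ of a member of $\mathcal F$.

*Proof.* Take the clusters of Lemma 3 for $r=\Delta/(K+1)$. Call $Y$ *small* if $\operatorname{diam}_\rho(Y)\le r/8$. A small $Y$ is *near* a cluster $C$ if $d_\rho(Y,C)\le3r/8$.

Two clusters near the same $Y$ are within distance $7r/8$, so $Y$ is near at most $k$ clusters. Two sets near the same cluster are within distance $\Delta$.

For $s\in[r/8,r/4]$, let $C_s=\{v:d_\rho(v,C)\le s\}$. Every $u\in N(C_s)$ satisfies $s<d_\rho(u,C)\le s+\rho(u)$. So if a small $Y$ meets $N(C_s)$, then $|s-d_\rho(Y,C)|\le\operatorname{diam}_\rho(Y)$, and $Y$ is near $C$. By averaging, we can choose $s=s(C)$ so that the small sets meeting $N(C_s)$ have total weight at most

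$$\frac{16}{r}\sum_{Y\text{ near }C}a_Y\operatorname{diam}_\rho(Y).$$

Let $S$ consist of all the sets $N(C_{s(C)})$ and all vertices of length more than $r/8$.

A component of $G-S$ that contains a vertex of $C$ lies in $C_{s(C)}$. Its diameter is therefore at most $Kr+r/2\le\Delta$.

For the small members of $\mathcal F$, sum the displayed bound over the clusters near them. Only small members of $\mathcal F^+$ appear, each at most $k$ times. Every other member of $\mathcal F$ satisfies $a_Y\le8a_Y\operatorname{diam}_\rho(Y)/r$. Thus $\beta=16k(K+1)$ works. ∎

A *star* is a vertex set in which some vertex is adjacent to all the others.

**Lemma 6 (separators meeting few stars).** Let $\mu$ be a nonnegative measure on the vertices of a graph $\Gamma$. Suppose a weighted family of stars has total weight at most $t^2\theta$, and the stars through any one vertex have total weight at most $\theta$. Then one can find $Z$ such that every component of $\Gamma-Z$ has measure at most $\mu(\Gamma)/8$, and the stars meeting $Z$ have total weight $O(t\theta)$.

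*Proof.* Put $\eta=1/(4h^2)$ and $\Delta=1/(4h^4)$. It suffices to prove the lemma with $1-\eta$ in place of $1/8$. Indeed, we can then apply it again in $\Gamma$, once for each of the at most eight components that are still too large, with $\mu$ restricted to that component. After $O(1/\eta)$ such phases, the union of the separators works.

Normalize $\mu$ to be a probability measure. We run $m=h+\binom h2$ rounds. Round $i$ applies Lemma 5 to the stars, with this $\Delta$ and the lengths

$$\omega_i=1/t+f_1+\dots+f_{i-1}.$$

If every resulting component has measure at most $1-\eta$, we stop. Otherwise let $C_i$ be a component of larger measure, and fix $z_i\in C_i$. For $v\in C_i$, choose a $v$–$z_i$ path $\gamma_i(v)$ of $\omega_i$-length at most $\Delta$. For other $v$, let $\gamma_i(v)$ be empty. Define

$$f_i(z)=\Pr_{v\sim\mu}[z\in\gamma_i(v)].$$

Each path has at most $\Delta t$ vertices, so $\sum_z f_i(z)\le t$. A star $Y$ has $\operatorname{diam}_{\omega_i}(Y)\le3/t+\sum_{j<i}f_j(Y)$. Hence $\sum_Ya_Y\operatorname{diam}_{\omega_i}(Y)\le(3+m)t\theta$, and the separator of every round meets stars of weight $O(t\theta)$.

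Suppose that we never stop. If $i<j$, then $f_i\le\omega_j$. So for independent $v,v'\sim\mu$,

$$\Pr[\gamma_i(v)\cap\gamma_j(v')\ne\emptyset]\le\mathbb E\,f_i(\gamma_j(v'))\le\Delta.$$

Let $F$ be $K_h$ with every edge subdivided three times. It is bipartite and has fewer than $2h^2$ edges. One side consists of the $h$ branch vertices and the $\binom h2$ midpoints; identify this side with the rounds. For each vertex $u$ of the other side, sample $v_u\sim\mu$ independently. Assign the path $\gamma_i(v_u)$ to the edge $iu$.

The probability that some assigned path is empty, or that the paths of two disjoint edges meet, is less than $2h^2\eta+2h^4\Delta=1$. Fix an outcome in which neither happens.

For each round $i$, the paths of the edges at $i$ have a connected union. The unions at the branch vertices are pairwise disjoint. The union at the midpoint of $ab$ meets the unions at $a$ and $b$, and no other union. This gives a $K_h$ minor, a contradiction. ∎

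**Lemma 7 (connected assignment).** Let $G$ be connected, with lengths $y$ and a nonempty set $Q$ of *roots*. Put $D(v)=d_y(v,Q)$. Suppose $V$ is partitioned into connected *atoms*, each root is a singleton atom, and $\operatorname{diam}_y(A)\le D(v)$ whenever $v$ lies in the atom $A$.

Then the atoms can be assigned to roots so that each root receives a connected set containing itself, and every $v$ is at distance $O(D(v))$ from its root.

*Proof.* First assign each root to itself. Then consider, in increasing order, the powers of two $R$ for which some $D(v)$ lies in $(R/2,R]$. At scale $R$, take the clusters of Lemma 3 for $r=4R$.

For a cluster $C$, take a shortest path to $Q$ from every $v\in C$ with $D(v)\le R$. Let $C^+$ be the union of the atoms that meet these paths. Every vertex of $C^+$ is within distance $2R$ of $C$. So the sets $C^+$ of one colour are disjoint, and each has diameter at most $(4K+4)R$. Every component of $G[C^+]$ contains a root, and every root in $C^+$ has length at most $R$.

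Process the colours in turn. Within each $C^+$, repeatedly take an unassigned atom adjacent to an assigned atom of $C^+$, and give it the same root. This assigns all of $C^+$ and preserves connectivity.

Consider the largest distance from an assigned non-root vertex to its root. Processing one colour increases it by at most $(4K+5)R$. After scale $R$ it is therefore at most $2k(4K+5)R$. Every $v$ is assigned by the end of a scale $R<2D(v)$. ∎

## 3. One separation step

Fix a connected $K_h$-minor-free graph $G$, positive $c$ and $x$, and integers $t$ and $M\le t^2$. No hidden constant below depends on $t$ or $M$.

A **task** $(U,P,\mathcal H)$ consists of:

* a set $U\subseteq V$;
* a set $P\subseteq U$ of *pinned* vertices;
* a set $\mathcal H$ of hubs, each with an anchor $q_p$ and a connected *region* $R_p\subseteq V$.

The regions must be pairwise disjoint, and $|P|+|\mathcal H|\le M$. Regions may contain vertices outside $U$, and an anchor need not lie in its region. The vertices of $(U\setminus P)\cap R_p$ are the *clients* of $p$.

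For a task, define

$$y(v)=\begin{cases}d_x(v,q_p)&v\in R_p,\\ x(v)&v\text{ in no region,}\end{cases}\qquad w(v)=\begin{cases}c(v)y(v)&v\in U\setminus P,\\0&\text{otherwise.}\end{cases}$$

Note that $y\ge x$. The *weight* of the task is $W=w(V)$.

Suppose $U\ne P$, and put $\theta=W/t^2>0$. Call $v$ *heavy* if $v\in P$ or $w(v)\ge\theta$. Set $b(v)=\theta$ for heavy $v$, and $b(v)=w(v)$ otherwise. Then $b(V)\le W+M\theta\le2t^2\theta$.

Given $S\subseteq V$, call the components of $G-S$ *pieces*. The *atoms* are the pieces and the singletons of $S$. For a union of atoms $Y$, let $\overline Y$ consist of $Y$ and the neighbours of all pieces in $Y$.

**Proposition 8.** Given a task with $U\ne P$ and a measure $\mu$ on $V$, one can compute in polynomial time:

* a set $S$ containing all heavy vertices and all regions;
* a union of atoms $Z$ and a function $a\ge b$;
* a hub set $\mathcal H'\supseteq\mathcal H$ with disjoint connected regions $R'_p$, where old hubs keep their anchors.

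Call $p$ *touched* if $R'_p$ meets $Z$, and put $R_p=\emptyset$ for new hubs. The following hold.

**(a)** Every component of $G-Z$ has measure at most $\mu(V)/8$.

**(b)** We have $a(v)=O(\theta)$ for all $v$, and $a(\overline Z)=O(t\theta)$.

**(c)** The new regions cover $\overline Z$, and $R_p\subseteq R'_p\subseteq R_p\cup\overline Z$. There are $O(t)$ touched hubs. Every untouched hub is old and has $R'_p=R_p$. Every piece in $Z$ lies inside one new region.

**(d)** Let $I_p$ be the union of the pieces of $Z$ that lie in $R'_p$. If $v\in U\cap S\cap\overline Z$ is not heavy and $v\in R'_p\cup N(I_p)$, then $c(v)\,d_x(v,q_p)=O(a(v))$.

*Proof.* **Step 1: roots.** Call a $y$-ball $B$ *big* if $b(N[B])\ge2\kappa\theta$. Scan the big balls in order of increasing radius, keeping each one that is disjoint from those already kept. Only radii that occur as distances need be scanned. By Lemma 4, at most $2t^2$ balls are kept.

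Let $Q$ consist of their centres, all heavy vertices, all vertices of all regions, and one arbitrary vertex. Only $O(t^2)$ roots lie outside the regions. Define

$$D(v)=d_y(v,Q),\qquad \rho(v)=y(v)/D(v)\le1.$$

If $B_y(v,r)$ is big, it meets a kept ball of radius at most $r$, so $D(v)\le2r$. Hence $B_y(v,D(v)/3)$ is not big.

Every vertex $u$ on a path $\pi$ starting at $v$ has $D(u)\le D(v)+y(\pi)$. Therefore $\rho(\pi)\ge y(\pi)/(D(v)+y(\pi))$. It follows that

$$B_\rho(v,\tfrac14)\subseteq B_y(v,D(v)/3),\qquad b\big(N[B_\rho(v,\tfrac14)]\big)<2\kappa\theta.\tag{1}$$

**Step 2: atoms.** Apply Lemma 5 with lengths $\rho$ and $\Delta=1/8$ to the singletons $\{v\}$, with weights $b(v)/\rho(v)$. Let $S$ be the result. Roots have $\rho=1$, so $Q\subseteq S$. Define

$$a(v)=b(v)/\rho(v)\ \text{ for }v\in S,\qquad a(v)=b(v)\ \text{ for }v\notin S.$$

The weight of $\{v\}$ times its diameter is $b(v)$. We use Lemma 5(2) in three ways.

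* Taking all singletons gives $a(V)\le(1+8\beta)b(V)=O(t^2\theta)$.
* Taking one singleton and using (1) gives $a(v)=O(\theta)$.
* For a piece $A$, take the singletons of $N(A)$, and fix $v\in A$. Then $A$ and all members of $\mathcal F^+$ lie in $N[B_\rho(v,\frac14)]$. So (1) gives $a(N[A])=O(\theta)$.

Thus there is $\theta'=O(\theta)$, with $\theta'\ge\theta$, such that $a(\overline A)\le\theta'$ for every atom $A$.

**Step 3: groups.** By (1), every piece $A$ has $\operatorname{diam}_y(A)\le D(v)$ for all $v\in A$. Singleton atoms satisfy this too. Apply Lemma 7.

For each $p\in\mathcal H$, merge the sets assigned to the vertices of $R_p$ into one *group*, with anchor $q_p$. For each other root $q$, its assigned set is a group with anchor $q$. This partitions $V$ into $O(t^2)$ connected groups. We claim that

$$d_x(v,q)=O(D(v))\quad\text{whenever $v$ lies in a group with anchor $q$.}\tag{2}$$

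Indeed, the root $u$ of $v$ satisfies $d_x(v,u)\le d_y(v,u)=O(D(v))$. If $u\in R_p$, then also $d_x(u,q_p)=y(u)\le d_y(v,u)$.

The bound in (2) also holds when $v$ is adjacent to a vertex $z$ in a piece of the group. In that case $D(z)\le y(z)+D(v)\le D(z)/8+D(v)$. So $D(z)\le2D(v)$, and $d_x(v,q)\le x(v)+d_x(z,q)=O(D(v))$.

**Step 4: the separator.** In each group, take a rooted spanning tree of the adjacency graph of its atoms. Repeatedly cut off an inclusion-minimal rooted subtree $Y$ (an atom with all its remaining descendants) such that $a(\overline Y)\ge2\kappa\theta'$. Call these subtrees, and the nonempty final remainders, *parts*. By Lemma 4, there are at most $a(V)/\theta'$ subtrees cut off, and so $O(t^2)$ parts in total.

Divide each part into its top atom and the subtrees rooted at the children of that atom. Contract each of these sets to a node, obtaining a minor $\Gamma$ of $G$. Every node $Y$ has $a(\overline Y)\le2\kappa\theta'$. Consider two kinds of stars in $\Gamma$:

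* the nodes of each part, with weight $\theta$;
* for each $v\in V$, the nodes $Y$ with $v\in\overline Y$, with weight $a(v)$.

A set of the second kind is a star centred at the node containing $v$. The total weight is $O(t^2\theta)$, and the weight through any node is $O(\theta)$.

Apply Lemma 6 with the measure induced by $\mu$. It gives a union of nodes $Z_0$ that satisfies (a), meets $O(t)$ parts, and has $a(\overline{Z_0})=O(t\theta)$. Obtain $Z$ by adding the top atom of each of those parts. Now (a) and (b) hold. Moreover, $Z$ is a union of $O(t)$ connected sets, each inside one group.

**Step 5: regions.** In each group, take its intersection with $Z$, together with its old region if it has one. Make each component of this set a region. A component containing $R_p$ keeps the hub $p$. Every other component gets a new hub, with the anchor of the group. Only $O(t)$ of these regions meet $Z$.

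Each vertex of $\overline Z$ that is still in no region is adjacent to a piece of $Z$. Add it to the region of one such piece. This gives (c).

In the situation of (d), $v$ lies in the group of $p$ or is adjacent to a piece of that group. By Step 3, $c(v)d_x(v,q_p)=O(c(v)D(v))$. Finally, $c(v)D(v)=w(v)/\rho(v)=a(v)$. ∎

## 4. Proof of Theorem 2

If $\varepsilon<1/n$, take $H=G$. Otherwise, let $W_*=\langle c,x\rangle$. Add $W_*/c(V)$ to every length. Then add $W_*/(n\,x(v))$ to each cost $c(v)$, using the new lengths. This triples $\langle c,x\rangle$, and $\operatorname{ex}_H$ is monotone in both arguments. After replacing $\varepsilon$ by $\varepsilon/3$, we may therefore assume

$$c(v)x(v)\ge\langle c,x\rangle/(3n)\quad\text{for all }v.\tag{3}$$

We treat the components of $G$ separately, so assume $G$ is connected. All paths $\pi(v,p)$ will be $x$-shortest paths in $G$. A tether from a copy of $v$ to $p$ thus *costs* $c(v)d_x(v,q_p)$, and $\operatorname{ex}_H(c,x)$ is the total cost.

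For each task $\tau=(U,P,\mathcal H)$ we build a splitting $H_\tau$ of $G[U]$, allowing anchors and tether paths anywhere in $G$. It contains the hubs $\mathcal H$ and a designated *principal* copy of each $v\in U$. We maintain two invariants.

* **(I1)** The principal copy of every client is tethered to its hub.
* **(I2)** The root bag of the tree decomposition contains $\mathcal H$ and the principal copies of $P$.

The initial task is $(V,\emptyset,\emptyset)$. If $U=P$, return $G[P]$ together with the isolated hubs, in a single bag. Now suppose $U\ne P$.

### The children of a task

Define $\mu$ by starting with $w/W$, and adding mass $1/M$ at each pinned vertex and at one vertex of each region. Then $\mu(V)\le2$. Apply Proposition 8.

Each component of $G-Z$ has measure at most $1/4$. Greedily pack these components into eight sets $O_1,\dots,O_8$, possibly empty, each of measure at most $1/2$. Put

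$$P'=P\cup\{\text{heavy vertices of }\overline Z\},\qquad X=(U\cap S\cap\overline Z)\setminus P'.$$

There are two kinds of children.

* For $i\le8$, an *outer child* has vertex set $U\cap(O_i\cup(Z\cap S))$. Its hubs are all touched hubs and the untouched hubs whose regions lie in $O_i$. They have the regions $R'_p$.
* For each touched hub $p$, an *inner child* has vertex set $U\cap N[I_p]$ and no hubs.

In each child, the pinned vertices are its vertices that lie in $P'$.

Every vertex and edge of $G[U]$ lies in some child. A vertex of $U\setminus(X\cup P')$ lies in exactly one: an outer child if it is outside $\overline Z$, and an inner child otherwise. A vertex of $X$ is a client in every outer child that contains it. To see this, note that its new region either is touched or lies within one component of $G-Z$.

By (b), $\overline Z$ contains $O(t)$ heavy vertices. So every child has at most $M/2+O(t)$ pinned vertices and hubs in total. Set $M=C_1t$ for a large enough constant $C_1$, and require $t\ge C_1$. Then the children are valid tasks, and $|P'|+|\mathcal H'|\le2M$.

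### Gluing

Take the splittings of the children. Identify the occurrences of each hub of $\mathcal H'$. For each $v\in P'$, identify its principal copies. Then add the following.

1. If $v\in X\cap N(I_p)$, tether its principal copy in the inner child of $p$ to $p$.
2. For each $v\in X$, create a new copy, which becomes principal. Tether it to every $p$ with $v\in R'_p\cup N(I_p)$.
3. For each client of $\tau$ that lies in $P'$, tether its principal copy to its hub.

Every other vertex keeps the principal copy from its unique child.

Property (S1) is inherited. For $v\in X$, the principal copy in each child shares a hub with the new principal copy, by (I1) or by rule 1. So (S2) holds for $v$, and it is immediate for the other vertices.

A client of $\tau$ lies in $S$. It therefore belongs to $X$, belongs to $P'$, or lies outside $\overline Z$. In these three cases (I1) follows from rule 2, rule 3 and induction, respectively.

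For the tree decomposition, create a root bag $B$ consisting of $\mathcal H'$ and the principal copies of $P'$. Attach the root bags of the children to it. Add $p$ to every bag of the inner child of $p$. For each copy created by rule 2, attach a leaf bag consisting of $B$ and that copy.

By (I2) for the children, this is a tree decomposition, and it satisfies (I2). If the recursion has $J$ levels, all bags have size at most $2M+1+J$.

### Weight and cost

Apply Lemma 4 to the touched regions, with $a$ restricted to $\overline Z$. By (b) and (c),

$$\sum_{p\text{ touched}}a(N[I_p])=O(t\theta)=O(W/t).\tag{4}$$

An unpinned vertex of an inner child is not heavy in $\tau$, so its weight in the child is $c(v)x(v)\le a(v)$. By (4), the inner children have total weight $O(W/t)$.

In an outer child, a vertex outside $\overline Z$ keeps its weight and its status as a client or non-client. Every other unpinned vertex lies in $X$, and has weight $O(a(v))$ by (d).

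Let $A_\tau$ be the total weight of the clients of $\tau$, and let $A^{\rm pin}_\tau$ be the weight of those in $P'$. For some $\alpha=O(1/t)$, the children $\sigma$ therefore satisfy

$$W_\sigma\le(\tfrac12+\alpha)W_\tau,\qquad \sum_\sigma W_\sigma\le(1+\alpha)W_\tau,\qquad A^{\rm pin}_\tau+\sum_\sigma A_\sigma\le A_\tau+\alpha W_\tau.$$

By (b), (d) and (4), we may also assume that the tethers of rules 1 and 2 cost at most $\alpha W_\tau$ in total. The tethers of rule 3 cost $A^{\rm pin}_\tau$. Writing $e_\tau=\operatorname{cost}(H_\tau)-A_\tau$, we obtain

$$e_\tau\le2\alpha W_\tau+\sum_\sigma e_\sigma.\tag{5}$$

Base tasks have $e_\tau=0$.

Take $t$ large enough that $\alpha\le1/6$. Weights then shrink by a factor of at least $3/2$ at each level. By (3), every non-base task has weight at least $\langle c,x\rangle/(3n)$. So the number of levels is at most some $J=O(\log n)$ that does not depend on $t$.

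Now choose $t=O(\varepsilon^{-1}\log n)$ so that $\alpha J\le\varepsilon/4$. The tasks of any one level have total weight at most $(1+\alpha)^J\langle c,x\rangle\le2\langle c,x\rangle$. The initial task has no clients, so summing (5) gives

$$\operatorname{ex}_H(c,x)\le4\alpha J\langle c,x\rangle\le\varepsilon\langle c,x\rangle.$$

The width is $O(M+J)=O(\varepsilon^{-1}\log n)$. Each level has at most $6n$ non-base tasks, each with $O(t)$ children. The size of $H$ and the running time are therefore polynomial. ∎

## 5. Approximation schemes

The algorithm does not know the optimal solution, so it cannot supply both $c$ and $x$. We remove this dependence with a standard consequence of the ellipsoid method [20].

**Fact C.** Let $\Pi$ be an explicitly given rational polyhedron. Suppose a polynomial-time procedure, given any rational point of $\Pi$, returns a linear inequality that the point violates. Suppose the encoding length of these inequalities is polynomially bounded, independently of the point. Then in polynomial time one can compute a list of these inequalities with no common solution in $\Pi$.

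**Lemma 9.** Given a nonzero $c\ge0$, one can compute in polynomial time a list of splittings of width $O(\varepsilon^{-1}\log n)$ with the following property: for every $x\ge0$, some member has $\operatorname{ex}_H(c,x)\le\varepsilon\langle c,x\rangle$. The same holds with the roles of $c$ and $x$ exchanged.

*Proof.* Let $\Pi=\{x\ge0:\langle c,x\rangle=1\}$. For $x\in\Pi$, Theorem 2 with $\varepsilon/2$ gives an $H$ such that $x$ violates the linear inequality $\operatorname{ex}_H(c,\cdot)\ge\varepsilon$. Its coefficients are sums of polynomially many values of $c$, so Fact C applies.

Scaling handles every $x$ with $\langle c,x\rangle>0$. The remaining $x$ follow by continuity, since the list is finite. The second statement has the same proof. ∎

### Permutation CSP Deletion

Given a splitting $H$, define an instance on $H$ as follows.

* Copies inherit their costs and lists, and ordinary edges inherit their matchings.
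* A hub $p$ cannot be deleted, and has the list $L(q_p)$.
* A tether from a copy of $v$ to $p$ carries the composition of the matchings along $\pi(v,p)$. This is again a partial matching.

**Lemma 10.**

1. Given a solution on $H$, let $S$ be the set of vertices that have a deleted copy. For each $v\notin S$, all copies of $v$ have the same label. These labels make $S$ a solution on $G$ of no greater cost.
2. Given a solution $S$ on $G$, there is a solution on $H$ of cost at most $c(S)+\operatorname{ex}_H(c,\mathbf 1_S)$. It deletes all copies of vertices in $S$, and gives each surviving copy the label of its vertex.

*Proof.* (1) Two surviving copies of $v$ tethered to the same hub are related to it by the same partial matching. So they have the same label. Now use (S2) and (S1).

(2) Give each hub the label of its anchor, or any label if the anchor is in $S$. Delete all copies of vertices in $S$, and every copy that has a tether whose path meets $S$. All remaining constraints hold.

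If a deleted copy has a tether, then it has one whose path meets $S$, so its cost is counted in $\operatorname{ex}_H(c,\mathbf 1_S)$. Otherwise, by (S2), it is the only copy of a vertex of $S$. ∎

For every $H$ from Lemma 9, solve the instance on $H$ exactly by dynamic programming, with at most $\ell+1$ states per bag vertex. Map the cheapest solution back to $G$. Lemma 10, applied to an optimal $S$, proves Theorem 1(1).

For edge deletion, subdivide every edge, give the new vertex the cost of the edge, and give the original vertices a prohibitive cost. One half of the edge carries its matching, and the other carries equality. Subdivision preserves $K_h$-minor-freeness.

### Separators and bisection

Use two labels, with equality on every edge. Designate one copy of each vertex. Let the dynamic program also count the surviving designated copies of each label. This adds a polynomial factor to the running time.

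For Balanced Vertex Separator, require both counts to be at most $m$. Neither transformation in Lemma 10 increases these counts, so the same proof applies.

For Minimum Bisection, subdivide as above. Give each original vertex a cost greater than twice the total edge cost, and count only the designated copies of original vertices. Forbid the deletion of copies of original vertices, and require exact balance.

For the right $H$, lifting an optimal bisection costs at most $(1+\varepsilon)\mathrm{OPT}$. The lifted solution therefore deletes no forbidden copy, and it has the required counts. Conversely, every solution on $H$ gives an exact bisection of no greater cost. This proves Theorem 1(2).

### Node-Weighted Steiner Tree

Let $x$ be the node weights, and use the second form of Lemma 9. In each $H$, give the copies their original weights and the hubs weight zero. Subdivide each tether by a vertex of weight $x(\pi(v,p))$. Designate one copy of each terminal.

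Find a lightest connected set containing the designated copies. The rank-based dynamic program of [21] does this deterministically in time $2^{O(\text{width})}$ times a polynomial. It is stated for edge weights. However, its states record which bag vertices are used, so we can add the weight of a used vertex when that vertex is forgotten.

Map copies to their vertices, hubs to their anchors, and subdivision vertices to their paths. The image is a connected set in $G$ that contains the terminals. Its weight is no greater, because the anchor of a used hub lies on the path of a used tether.

Conversely, let $Y$ be the vertex set of an optimal tree. Take all copies of vertices of $Y$, with their tethers and the adjacent hubs. This set is connected by (S1) and (S2). Each copy of $v$ either is the only one, or has a tether of weight at least $x(v)$. The total weight is therefore at most $x(Y)+2\operatorname{ex}_H(\mathbf 1_Y,x)$. For some $H$ in the list, this is at most $(1+2\varepsilon)x(Y)$. Rescaling $\varepsilon$ proves Theorem 1(3).

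*Remark.* By the minimax theorem, some distribution on the list satisfies $\mathbb E\operatorname{ex}_H(c,x)\le\varepsilon\langle c,x\rangle$ for all $c\ge0$. Put edge lengths on subdivision vertices, and let $Y$ be a shortest path. The argument above then gives the width and distortion bounds of [11].

## 6. Multiway cut

Let $T$ be the set of terminals. As usual, terminals cannot be deleted, which we model by a prohibitive cost, and they are pairwise non-adjacent. The variant with deletable terminals reduces to this one by attaching pendant terminals. The edge version reduces to it by subdivision. We delete all zero-cost vertices in advance.

Using one label per terminal would give only quasi-polynomial time. We show how to reduce to lists of constant size.

### Preprocessing

We first arrange that

$$\Lambda:=\sum_{s\in T}c(N(s))\le2\,\mathrm{OPT}.\tag{6}$$

This is the known persistence reduction [22, 23]. We include a proof for weighted graphs.

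Consider families $(U_s)_{s\in T}$ of disjoint, pairwise non-adjacent sets with $s\in U_s$. Define

$$\Phi(U)=\sum_v c(v)\min\big(2,\ |\{s:v\in N(U_s)\}|\big).$$

Half of these multiplicities form a feasible solution of the standard path relaxation, of value $\Phi(U)/2$. The half-integrality theorem of [5] says that this solution is optimal when $U_s$ is the set at distance zero from $s$ in an optimal fractional solution. So we can compute a minimizer $U$ of $\Phi$ in which every $U_s$ is connected.

Let $S$ be an optimal multiway cut, and let $C_s$ be the component of $s$ in $G-S$. Then $\Phi(U)\le\Phi(C)\le2\,\mathrm{OPT}$. Put

$$A=S\cap\bigcup_sU_s,\qquad B=\bigcup_s\big(N(U_s)\setminus(C_s\cup S)\big).$$

Replace each $U_s$ by $U_s\cap C_s$. The multiplicity in $\Phi$ rises by at most one on $A$, falls by at least one on $B$, and rises nowhere else. Minimality of $U$ gives $c(B)\le c(A)$.

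The set $(S\setminus A)\cup B$ is also a multiway cut. Indeed, a path between two terminals has a subpath from some $N(U_s)$ to some $N(U_{s'})$, with $s\ne s'$, that avoids all the sets of $U$. If the path avoided the new cut, this subpath would join $C_s$ to $C_{s'}$ in $G-S$.

Thus some optimal cut avoids every $U_s$. Contract each $U_s$ into $s$. Then delete the vertices adjacent to two terminals, which every solution must contain. If their cost is $f$, the optimum drops by $f$, and the remaining instance has $\Lambda=\Phi(U)-2f$. So it satisfies (6), and it is still $K_h$-minor-free.

From now on, $\mathrm{OPT}$, $S$ and $C_s$ refer to this instance. We have $\mathrm{OPT}\le\Lambda$, and we may assume $\Lambda>0$.

### Short lists

**Lemma 11.** In polynomial time one can compute a list of families $(Y_s)_{s\in T}$, where $s\in Y_s$ and every vertex lies in at most $e^{O(1/\varepsilon)}$ sets of each family, with the following property. For at least one family, some multiway cut of cost at most $(1+\varepsilon)\mathrm{OPT}$ leaves the component of each $s$ inside $Y_s$.

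*Proof.* Put $\lambda_s=c(N(s))$ and $c_s(v)=\min(c(v),\lambda_s)$. Let $\Pi$ be the polyhedron of nonnegative $(g,z)$ that satisfy

$$g_s(s)=1,\qquad \sum_sg_s(v)\le1,\qquad \sum_{s,v}c_s(v)z_s(v)\le2\delta\Lambda,$$

and $g_s(u)\le g_s(v)+z_s(v)$ for all $s$ and all ordered pairs of adjacent vertices $u,v$.

*The optimum gives a point of $\Pi$.* Take $g_s=\mathbf 1_{C_s}$ and $z_s=\mathbf 1_{N(C_s)}$. Only the budget constraint needs proof. Consider the bipartite minor between $S$ and the contracted sets $C_s$, with node weights $c(v)$ and $\lambda_s$. Apply Fact A to the nodes of weight above a threshold, and integrate over the threshold. This gives

$$\sum_s\sum_{v\in N(C_s)}\min(c(v),\lambda_s)\le\delta\,(c(S)+\Lambda)\le2\delta\Lambda.$$

*Every point of $\Pi$ has a good family.* For a family $Y$, define the linear function

$$\operatorname{loss}_Y(g)=\sum_s\sum_{v\in N(Y_s)}c_s(v)g_s(v).$$

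Let $\sigma=6\delta/\varepsilon$. Given $(g,z)\in\Pi$, choose $\gamma$ so that $\ln\gamma$ is uniform in $[-\sigma,0]$. Set $Y_s=\{v:g_s(v)\ge\gamma\}$. Then $s\in Y_s$, and each vertex lies in at most $e^\sigma$ sets.

If $v\in N(Y_s)$, then $g_s(v)<\gamma\le g_s(v)+z_s(v)$. When $g_s(v)>0$, this event has probability at most

$$\frac1\sigma\ln\Big(1+\frac{z_s(v)}{g_s(v)}\Big)\le\frac{z_s(v)}{\sigma g_s(v)}.$$

Hence the expected loss is at most $2\delta\Lambda/\sigma=\varepsilon\Lambda/3$. Only polynomially many families arise as $\gamma$ varies. So we can find one for which $(g,z)$ violates the inequality $\operatorname{loss}_Y\ge\varepsilon\Lambda/2$.

Fact C now gives a list of families such that every point of $\Pi$ has loss less than $\varepsilon\Lambda/2$ for one of them. For the point given by the optimum, (6) shows that some family satisfies

$$\sum_sc_s\big(N(Y_s)\cap C_s\big)\le\varepsilon\,\mathrm{OPT}.$$

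For each $s$, add to $S$ the cheaper of the two sets $N(Y_s)\cap C_s$ and $N(s)$. Neither contains a terminal. The cheaper one costs at most $c_s(N(Y_s)\cap C_s)$. In either case, the new component of $s$ lies inside $Y_s$. ∎

For each family, form a Permutation CSP Deletion instance with equality on all edges. A terminal $s$ has the list $\{s\}$. Every other vertex $v$ has the list $\{0\}\cup\{s:v\in Y_s\}$, where $0$ is an extra label for components without a terminal.

Every solution that deletes no terminal is a multiway cut. By Lemma 11, one of these instances has optimum at most $(1+\varepsilon)\mathrm{OPT}$. Theorem 1(1), with $\ell=e^{O(1/\varepsilon)}$, gives a $(1+\varepsilon)^2$-approximation in time $n^{O(1/\varepsilon^2)}$. Rescaling $\varepsilon$ completes the proof of Theorem 1. ∎

## 7. Open problems

Our exponents depend on $\varepsilon$, and we do not know whether running time $f(\varepsilon)n^{O(1)}$ is possible. Our results also do not cover the 2-connected problems of [1], such as Subset Feedback Vertex Set.
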